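\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{mainThm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Hyp}[subsubsection]{Hypothesis}
\newtheorem{eg}[subsubsection]{Example}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\g}{\mathsf{G}}
\newcommand{\h}{\mathsf{H}}
\newcommand{\f}{\mathsf{F}}
\newcommand{\gx}{(\mathsf{G},\mathsf{X})}
\newcommand{\hy}{(\mathsf{H},\mathsf{Y})}
\newcommand{\scrs}{\mathscr{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
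\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\tH}{\widehat{\mathrm{H}}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\mult}{\operatorname{mult}}

\title[Smith theory and base change for coherent cohomology]{On Smith theory and base change for the coherent cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

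\begin{document}

\begin{abstract}
We prove a base change theorem for Hecke eigenclasses in the coherent cohomology of the special fibers of Shimura varieties of Hodge type. If $\f$ is a totally real Galois extension of $p$-power degree in which $p$ splits, then every mod $p$ eigensystem has a base change to $\f$ in the same weight, with at least the same multiplicity. The weight may be irregular, and the classes need not lift to characteristic zero. When $p$ exceeds the dimension, the same holds for all totally real cyclic extensions of degree $p$ that are unramified at $p$. For the proof, we develop a Smith theory for coherent sheaves and apply it to the Galois action on the Piatetski-Shapiro construction.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Fix a prime $p$ and a Shimura datum $\gx$ of Hodge type that is unramified at $p$. To a totally real Galois field $\f$ with group $\Gamma$, the Piatetski-Shapiro construction attaches a second datum $\hy$ of Hodge type, where $\h$ agrees with $\Res_{\f/\Q}\g_{\f}$ up to center. The group $\Gamma$ acts on the integral models for $\hy$, and van Hoften and Sempliner \cite{vHS} identify the fixed points, under some hypotheses, with the integral models for $\gx$. Langlands functoriality predicts another relation between the two data: automorphic forms for $\g$ should have a base change to $\h$. We will use the geometry of the fixed points to prove this prediction for automorphic forms modulo $p$, by which we mean Hecke eigenclasses in the coherent cohomology of the special fibers.

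\subsection{Main results}
Let $k=\overline{\mathbb{F}}_p$ and let $W$ be its ring of Witt vectors. We work over a totally real base field $\f_0$, and suppose that $\g$ is generated by the scalars and $\Res_{\f_0/\Q}\g^{\flat}$, for a reductive subgroup $\g^{\flat}$ of a symplectic group over $\f_0$. Let $\f/\f_0$ be a totally real Galois extension with group $\Gamma$, with $p$ unramified in $\f$, and let $\h$ be generated by the scalars and $\Res_{\f/\Q}\g^{\flat}_{\f}$, see Section \ref{Sec:PS}. Every datum of Hodge type has this form with $\f_0=\Q$, and then $\h$ is the group called $\h_1$ in \cite{vHS}.

Let $K=K_pK^p\subset \h(\A_f)$ be a $\Gamma$-stable compact open subgroup with $K_p$ hyperspecial and $K^p$ neat. Let $X$ and $Z$ be smooth toroidal compactifications over $W$ of the integral models $\scrs_K\hy$ and $\scrs_{K^{\Gamma}}\gx$. A weight $\kappa$ for $\g$ gives an automorphic vector bundle $\cV_{\kappa}$ on $Z$. Repeating $\kappa$ at the archimedean places of $\f$ gives a weight $\kappa_{\f}$ for $\h$. We fix $\epsilon\in\{0,1\}$, and write $\cV^{\epsilon}_{\kappa}$ for the canonical extension if $\epsilon=0$ and for the cuspidal one if $\epsilon=1$.

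Let $\bT_{\g}$ and $\bT_{\h}$ be the spherical Hecke algebras away from $p$ and the bad primes. An \emph{eigensystem} is a ring homomorphism from one of them to $k$. An eigensystem $\chi$ for $\g$ has a base change $\chi_{\f}$, defined as usual on Satake parameters. Writing subscripts for generalized eigenspaces, we put
\[
\mult_{\kappa}(\chi)=\sum_a \dim \rH^a(Z_k,\cV_{\kappa}^{\epsilon})_{\chi},\qquad
\mult_{\kappa_{\f}}(\psi)=\sum_a \dim \rH^a(X_k,\cV_{\kappa_{\f}}^{\epsilon})_{\psi}.
\]

\begin{Hyp}\label{Hyp:Main}
One of the following holds.
\begin{enumerate}[label=(\alph*)]
\item The group $\Gamma$ is a $p$-group, and the primes of $\f_0$ above $p$ split completely in $\f$.
\item The group $\Gamma$ has order $p$, and $\dim Z_k\le \max(2,p-1)$.
\end{enumerate}
\end{Hyp}

\begin{mainThm}[Theorem \ref{Thm:BaseChange}]\label{Thm:IntroBaseChange}
Assume Hypothesis \ref{Hyp:Main}, and let $\kappa$ be any weight. If an eigensystem $\chi$ occurs in $\rH^*(Z_k,\cV^{\epsilon}_{\kappa})$, then $\chi_{\f}$ occurs in $\rH^*(X_k,\cV^{\epsilon}_{\kappa_{\f}})$. More precisely, every eigensystem $\psi$ for $\h$ satisfies
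\[
\sum_{\chi_{\f}=\psi}\mult_{\kappa}(\chi)\le \mult_{\kappa_{\f}}(\psi).
\]
\end{mainThm}

There is no regularity assumption on $\kappa$ and no genericity or liftability assumption on $\chi$. The prime $p=2$ is allowed, and Galois representations are not used.

\begin{eg}
Take $\g=\operatorname{GSp}_{2g}$, with principal level $n\ge 3$ prime to $p$. Then the base change of any mod $p$ Siegel eigenform of weight $\kappa$ occurs in the coherent cohomology of the Hilbert--Siegel variety for $\f$, in level $n$ and parallel weight $\kappa$. Here $\f$ may be any totally real Galois $p$-extension of $\Q$ in which $p$ splits. If $g=1$ or $p>g(g+1)/2$, it may also be any totally real cyclic field of degree $p$ that is unramified at $p$. This covers Katz forms of weight one, and forms of weight two for $g=2$.
\end{eg}

The theorem has two limitations. It does not specify the cohomological degree in which $\chi_{\f}$ occurs. Moreover, we have not been able to remove the bound on the dimension when a prime above $p$ is inert, see Remark \ref{Rem:Inert}.

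\subsubsection{Tate cohomology}
Suppose that $\Gamma$ has order $p$ and that $\psi$ is $\Gamma$-invariant. Then $\psi$ cuts out a direct summand $C_{\psi}$ of $\RG(X_k,\cV^{\epsilon}_{\kappa_{\f}})$ in the derived category of $k[\Gamma]$-modules. We deduce Theorem \ref{Thm:IntroBaseChange} from a computation of its Tate cohomology, which also describes the image of base change.

\begin{mainThm}[Theorem \ref{Thm:Tate}]\label{Thm:IntroTate}
Assume Hypothesis \ref{Hyp:Main} and that $\Gamma$ has order $p$. Then
\[
\sum_{\chi_{\f}=\psi}\mult_{\kappa}(\chi)\le \dim\tH^0(\Gamma,C_{\psi}).
\]
If the complex Shimura variety for $\gx$ is the whole fixed locus of $\Gamma$, then equality holds. In that case $\psi$ is a base change from weight $\kappa$ if and only if $C_{\psi}$ is not a perfect complex of $k[\Gamma]$-modules.
\end{mainThm}

Sufficient conditions for the assumption on the fixed locus are given in \cite[Section 3.6]{vHS}.

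\subsubsection{Smith theory for coherent sheaves}
The main ingredient is a general statement about automorphisms of order $p$, which we state here in the absence of a boundary. Let $X$ be any smooth projective $W$-scheme with an action of a group $\Gamma$ of order $p$, such that the tangent space at every fixed $k$-point is a free $k[\Gamma]$-module. Let $Z$ be a connected component of $X^{\Gamma}$. For a vector bundle $\cE$ on $X$, put $\rN\cE=\bigotimes_{\gamma\in\Gamma}\gamma^*\cE$. A \emph{retraction of order $n$} is a retraction $r$ onto $Z$ of the subscheme defined by the $n$-th power of the ideal of $Z$, together with an isomorphism there between $\cE$ and $r^*(\cE|_Z)$.

\begin{mainThm}[Proposition \ref{Prop:Norm}, Theorem \ref{Thm:Degeneration}]\label{Thm:IntroSmith}
There is a spectral sequence converging to a direct summand of $\tH^*(\Gamma,\RG(X,\rN\cE))$, in which $E_2^{a,b}$ is the Frobenius twist of $\rH^a(Z_k,\cE)$ for $b$ even and is zero for $b$ odd. It degenerates if there is a retraction of infinite order, or if $\dim Z_k<p$ and there is a retraction of order $p$.
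\end{mainThm}

\subsection{Motivation}
For singular cohomology, Treumann and Venkatesh \cite{TV} proved that Smith theory gives mod $p$ functoriality along automorphisms of order $p$, and in particular cyclic base change for torsion classes. Related ideas appear in the work of Ash \cite{Ash} and Clozel \cite{Clozel}, and Feng \cite{Feng} developed the method for moduli of shtukas. Theorem \ref{Thm:IntroBaseChange} is a coherent counterpart of the base change theorem of \cite{TV}.

The point of working with coherent cohomology is that it sees irregular weights, where mod $p$ classes need not lift. Under some hypotheses, Boxer \cite{Boxer} and Goldring--Koskivirta \cite{GK} show that a coherent eigensystem also occurs in a larger weight, where it does lift. This forgets $\kappa$, which is expected to record the behavior at $p$ of the associated Galois representation.

For Hilbert modular forms, the conjecture of Diamond--Sasaki \cite{DS} expresses the possible weights in terms of crystalline lifts, and so suggests that base change should preserve them. In this case one can approach the question through Galois representations. For example, the companion form theorem of Gee--Kassaei \cite{GeeKassaei} produces forms of parallel weight one, in degree zero, under conditions on the residual representation. For general groups and irregular weights we know of no earlier result.

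\subsection{Proofs of the main theorems}
Classical Smith theory says that restriction to the fixed locus is an isomorphism on Tate cohomology. This is false for coherent sheaves. The restriction of $\rN\cE$ to $Z$ is $\cE^{\otimes p}$, and on Tate cohomology sheaves the restriction map is the Frobenius $\cE\to\Fr^*\cE$. In particular it multiplies weights by $p$.

We compare the two sides in the opposite direction, by lifting a local section of $\cE|_Z$ and taking its norm. This identifies the Tate cohomology sheaf of $\rN\cE$ with the Frobenius twist of $\cE|_{Z_k}$. It globalizes the classical computation of the Tate cohomology of a $p$-th tensor power, see e.g.\ \cite{Kaledin}. On $q$-expansions, the same mechanism underlies the congruences of Ritter--Weiss \cite{RW}.

\subsubsection{}
The norm is additive only on cohomology, so we get a spectral sequence, and its differentials could a priori kill an eigensystem. Proving degeneration is the main difficulty. Given a retraction of infinite order, we compare $Z\subset X$ with the diagonal in $Z^p$, where degeneration follows from the K\"unneth formula. Given a retraction of order $p$, we identify the Tate cohomology of the corresponding infinitesimal neighborhood with the de Rham complex of $Z_k$, and apply the theorem of Deligne--Illusie \cite{DI}. This second argument is close in spirit to the work of Kaledin \cite{Kaledin}.

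\subsubsection{}
For Shimura varieties, the Hermitian domain $\mathsf{Y}$ is locally a product of copies of $\mathsf{X}$. Projection to one factor defines an algebraic foliation of the kind studied in \cite{GdS}, and we retract along its leaves. The denominators that appear are factorials, so the retraction is always integral to order $p$. At split primes we use deformations of $p$-divisible groups to show that it is integral to all orders.

Finally, we pass from Tate cohomology to Hecke eigenvalues with the Brauer homomorphism, following \cite{TV}. The fact that the fixed locus is governed by the action on tangent spaces is taken from \cite[Theorem 2(3)]{vHS}. We need it at the boundary and on Hecke correspondences, and we prove the required version directly.

\subsection{Outline of the paper}
Section \ref{Sec:Prelim} fixes notation for Tate cohomology and normal crossings pairs. Section \ref{Sec:Smith} does not involve Shimura varieties, and proves Theorem \ref{Thm:IntroSmith}. In Section \ref{Sec:Shimura} we study the fixed points of toroidal compactifications and construct the retractions. Theorems \ref{Thm:IntroTate} and \ref{Thm:IntroBaseChange} are deduced in Section \ref{Sec:BaseChange}.

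\section{Preliminaries}\label{Sec:Prelim}
In this section and the next, $\Gamma$ is a group of order $p$ with generator $\sigma$. A subscript $k$ denotes (derived) reduction modulo $p$. We write $\Fr$ for the absolute Frobenius, and $V^{(p)}=V\otimes_{k,\Fr}k$ for a $k$-vector space $V$.

\subsection{Tate cohomology}\label{Sec:TatePrelim}
Let $M$ be a $W[\Gamma]$-module, or a sheaf of such. Let $\rT(M)$ be the complex with $M$ in every degree, whose differential is $\sigma-1$ in even degrees and $\sum_{\gamma}\gamma$ in odd degrees. The functor $\rT$ is exact, so it extends to the bounded derived category by taking total complexes. We write $\tH^n(C)=\tH^n(\Gamma,C)$ for the cohomology of $\rT(C)$. These groups are $2$-periodic, are killed by $p$, and vanish on induced modules. For a $\Gamma$-set $Q$ we have
\begin{equation}\label{Eq:Permutation}
\tH^0(W[Q])=k[Q^{\Gamma}],\qquad \tH^1(W[Q])=0.
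\end{equation}
A bounded complex $C$ of finite $k[\Gamma]$-modules is perfect if and only if $\tH^0(C)=0$. Indeed, modulo perfect complexes $C$ is a module, and every Jordan block of size less than $p$ has nonzero $\tH^0$.

\begin{Lem}\label{Lem:Tate}
Let $C$ be a bounded complex of $W[\Gamma]$-modules with finitely generated cohomology.
\begin{enumerate}
\item There is a functorial exact sequence $0\to\tH^0(C)\to\tH^0(C_k)\to\tH^1(C)\to0$.
\item The space $\tH^0(C_k)$ has a functorial finite filtration whose $a$-th graded piece is a subquotient of $\rH^a(C_k)$.
\item If $C=P^{\otimes p}$ for a perfect complex $P$ of $W$-modules, with $\Gamma$ permuting the factors, then $\dim\tH^0(C_k)=\dim\rH^*(P_k)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) comes from the triangle $C\xrightarrow{p}C\to C_k$, and part (2) from the spectral sequence $\tH^b(\rH^a(C_k))\Rightarrow\tH^{a+b}(C_k)$. In part (3), the complex $C_k$ is equivariantly quasi-isomorphic to $\rH^*(P_k)^{\otimes p}$. After choosing a homogeneous basis of $\rH^*(P_k)$, this is a sum of shifts of free modules and of one trivial module for each basis vector.
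\end{proof}

\subsection{Pairs}
A \emph{pair} $(X,D)$ is a smooth projective equidimensional $W$-scheme $X$ with a relative strict normal crossings divisor $D$. We put $X^{\circ}=X\setminus D$. We write $\Omega_X$ for the sheaf of differentials with logarithmic poles along $D$, and $\Theta_X$ for its dual. For a vector bundle $\cE$ and $\epsilon\in\{0,1\}$ we put $\cE^{\epsilon}=\cE(-\epsilon D)$.

\begin{Def}
A morphism $f:(X',D')\to(X,D)$ of pairs is a \emph{cover} if $f^{-1}(X^{\circ})=X'^{\circ}$, if $f$ is finite \'etale over $X^{\circ}$, and if $\mathrm{R}^if_*\cO_{X'}^{\epsilon}=0$ for $i>0$ and both values of $\epsilon$.
\end{Def}

Since $X$ is normal, the trace of a cover extends from $X^{\circ}$ to a map $f_*\cO_{X'}^{\epsilon}\to\cO_X^{\epsilon}$. So there are pullback and trace maps between $\RG(X,\cE^{\epsilon})$ and $\RG(X',(f^*\cE)^{\epsilon})$. They reduce modulo $p$ to the corresponding maps for the special fibers.

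\section{Smith theory for coherent sheaves}\label{Sec:Smith}
We first describe the fixed locus and compute Tate cohomology locally along it. We then study the functoriality and the degeneration of the resulting spectral sequence.

\subsection{Fixed points}\label{Sec:Fixed}
\begin{Def}
An action of $\Gamma$ on a pair $(X,D)$ is \emph{of diagonal type} if for every $x\in X(k)^{\Gamma}$, the components of $D$ through $x$ are $\Gamma$-stable and the fiber $\Omega_X(x)$ is a free $k[\Gamma]$-module.
\end{Def}

The basic example is the permutation action on a $p$-fold product, with empty boundary. For the rest of Section \ref{Sec:Smith} we fix an action of diagonal type.

Let $x\in X(k)^{\Gamma}$ lie on exactly $c$ components of $D$. We call $x_1,\dots,x_m\in\mathfrak{m}_x$ \emph{adapted} if $x_1,\dots,x_c$ are equations for these components and
\[
d\log x_1,\dots,d\log x_c,\ dx_{c+1},\dots,dx_m
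\]
is a $k[\Gamma]$-basis of $\Omega_X(x)$. Since $k[\Gamma]$ is local, it is equivalent to ask for a $k$-basis of the coinvariants. For $0<i<p$ we then put
\[
y_{j,i}=\sigma^i(x_j)/x_j-1\quad(j\le c),\qquad y_{j,i}=\sigma^i(x_j)-x_j\quad(j>c).
\]

\begin{Lem}\label{Lem:Adapted}
Adapted elements exist. For any choice of them, the elements $p$, $x_j$ and $y_{j,i}$ form a regular system of parameters of $\cO_{X,x}$.
\end{Lem}
\begin{proof}
Taking residues gives a $\Gamma$-invariant surjection $\Omega_X(x)\to k^c$, whose kernel is the cotangent space of the boundary stratum of $X_k$ through $x$. So $d\log x_1,\dots,d\log x_c$ are independent in the coinvariants, and they can be completed to a basis by differentials of elements of $\mathfrak{m}_x$.

For $j\le c$ the unit $\sigma(x_j)/x_j$ has norm $1$. Its value at $x$ is thus a $p$-th root of unity in $k$, hence is $1$. It follows that $y_{j,i}\in\mathfrak{m}_x$ and that $dy_{j,i}=(\sigma^i-1)\,d\log x_j$ in $\Omega_X(x)$. Therefore the $dx_j$ for $j>c$, together with all the $dy_{j,i}$, form a basis of the kernel of the residue map.
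\end{proof}

\subsubsection{}\label{Sec:Model}
Take variables $t_{j,i}$ for $1\le j\le m$ and $i\in\Z/p$. Let $A$ be the $W$-algebra spanned by the Laurent monomials $\prod t_{j,i}^{a_{j,i}}$ with $\sum_i a_{j,i}\ge0$ for $j\le c$ and $a_{j,i}\ge 0$ for $j>c$. By Lemma \ref{Lem:Adapted}, the equivariant map $A\to\cO_{X,x}$ sending $t_{j,i}$ to $\sigma^i(x_j)$ identifies $\widehat{\cO}_{X,x}$ with a completion of $A$. The ideal of $D$ is generated by $\prod_{j\le c}t_{j,0}$.

Let $X^{\fix}$ be the scheme-theoretic closure of $(X^{\circ})^{\Gamma}$ in $X$.

\begin{Prop}\label{Prop:Fixed}
Near $x$, the subscheme $X^{\fix}$ is cut out by the $y_{j,i}$. In particular it is smooth over $W$ and transverse to $D$. Moreover $X^{\fix}(k)=X(k)^{\Gamma}$.
\end{Prop}
\begin{proof}
We may compute in $\operatorname{Spec}A$. The fixed locus is defined by the conditions that $t_{j,i}$ is independent of $i$ for all $j$, and that $u_j=t_{j,i+1}/t_{j,i}$ is independent of $i$ for $j\le c$. These conditions force $u_j=1$ where $t_{j,0}$ is invertible. They force $u_j^p=1$ everywhere, so that $u_j=1$ at all $k$-points.
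\end{proof}

From now on $Z$ is a union of connected components of $X^{\fix}$, and $I$ is its ideal sheaf. We regard $Z$ as a pair with boundary $D\cap Z$. Its relative dimension is $m=\dim(X_k)/p$.

\subsection{Tate cohomology of norms}
Let $\cV$ be an equivariant coherent sheaf on $X$, and let $q:X\to X/\Gamma$ be the quotient. The hypercohomology of $\rT(q_*\cV)$ is $\tH^*(X,\cV):=\tH^*(\RG(X,\cV))$. Its cohomology sheaves are killed by $p$ and vanish where the action is free, so they are supported on $X^{\fix}_k$. Let $\cT_Z(\cV)$ be the restriction of $\rT(q_*\cV)$ to the topological space $Z_k$, and let $\tH^*_Z(X,\cV)$ be its hypercohomology. Then $\tH^*_Z(X,\cV)$ is a direct summand of $\tH^*(X,\cV)$, and the two are equal if $Z=X^{\fix}$.

For a vector bundle $\cE$ on $X$, the bundle $\rN\cE=\bigotimes_{\gamma}\gamma^*\cE$ is equivariant. A section $s$ of $\cE$ over a $\Gamma$-stable open has an invariant norm $\rN s=\bigotimes_{\gamma}\gamma^*s$. Its class in $\tH^0$ is additive in $s$, because the mixed terms of $\rN(s+s')$ form free orbits.

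\begin{Prop}\label{Prop:Norm}
The complex $\cT_Z((\rN\cE)^{\epsilon})$ has no cohomology in odd degrees, and the norm induces a Frobenius-semilinear isomorphism from $\cE^{\epsilon}|_{Z_k}$ to its cohomology sheaf in degree zero. Thus there is a spectral sequence
\begin{equation}\label{Eq:SS}
E_2^{a,b}=\begin{cases}\rH^a(Z_k,\cE^{\epsilon})^{(p)}& b\text{ even}\\ 0& b\text{ odd}\end{cases}
\quad\Longrightarrow\quad \tH^{a+b}_Z(X,(\rN\cE)^{\epsilon}).
\end{equation}
The spectral sequence for $\cE$ and $\epsilon=1$ is isomorphic to the one for $\cE(-D)$ and $\epsilon=0$.
\end{Prop}
\begin{proof}
We check this on stalks at $x\in Z(k)$. Put $B=\cO_{X,x}$ and $\overline{B}=\cO_{Z_k,x}$. The ring $B$ is finite over the Noetherian local ring $B^{\Gamma}$. So the Tate cohomology groups of a finite equivariant $B$-module are finite $B^{\Gamma}$-modules, and their formation commutes with completion.

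Suppose first that $\cE=\cO_X$ and $\epsilon=0$. The ring $A$ of Section \ref{Sec:Model} is a permutation module, and its invariant monomials are the monomials in the elements $\prod_it_{j,i}$. By \eqref{Eq:Permutation} we get
\[
\tH^0(\widehat{B})=k[[\rN x_1,\dots,\rN x_m]],\qquad \tH^1(\widehat{B})=0.
\]
Restriction to $Z_k$ sends $\rN x_j$ to $x_j^p$. Hence the restriction map $\tH^0(B)\to\overline{B}$ is injective, and its image lies in the kernel of $d$, which is $\overline{B}^p$. It sends $\rN b$ to $\overline{b}^p$. It follows that $\rN:B\to\tH^0(B)$ is surjective and has the same kernel as $B\to\overline{B}$.

For general $\cE$, choose a basis $s_{\alpha}$ of $\cE_x$. Then $(\rN\cE)_x$ is the direct sum of the modules $B\cdot\rN s_{\alpha}$ and of an induced module. This proves the case $\epsilon=0$.

For $1\le n\le p$, the ideal of $nD$ in $A$ is spanned by the monomials with $\sum_ia_{j,i}\ge n$ for all $j\le c$. The set of invariant monomials among them does not depend on $n$. So the inclusion of $\rN(\cE(-D))=(\rN\cE)(-pD)$ in $(\rN\cE)(-D)$ induces a quasi-isomorphism on $\cT_Z$. This proves the remaining claims.
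\end{proof}

\subsection{Pullbacks and traces}
\begin{Lem}\label{Lem:Trace}
Let $f:(X',D')\to(X,D)$ be an equivariant cover, where the action on $X'$ is also of diagonal type. Put $Z'=X'^{\fix}\cap f^{-1}(Z)$, and suppose that $g:Z'\to Z$ is a cover. Then the pullback and the trace along $f$ induce morphisms between the spectral sequences \eqref{Eq:SS} for $(Z,\cE)$ and $(Z',f^*\cE)$. On the second page, these are the Frobenius twists of the pullback and the trace along $g$.
\end{Lem}
\begin{proof}
The claim for pullbacks holds because they commute with norms. For traces, put $\cE'=f^*\cE$ and $\cV'=(\rN\cE')^{\epsilon}$. Since $f$ is a cover, the sheaf $\cV'$ is $f_*$-acyclic, and so $\mathrm{R}g_*\cT_{Z'}(\cV')=\cT_Z(f_*\cV')$. Since $g$ is a cover, the cohomology sheaves of $\cT_{Z'}(\cV')$ are $g_*$-acyclic. So the hypercohomology spectral sequences of $\cT_{Z'}(\cV')$ and $\cT_Z(f_*\cV')$ agree. The trace $f_*\cV'\to(\rN\cE)^{\epsilon}$ now gives a morphism of spectral sequences, which on the second page comes from a map of coherent sheaves
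\[
g_*(\cE'^{\epsilon}|_{Z'_k})\to\cE^{\epsilon}|_{Z_k}.
\]
The target is locally free, so we may identify this map after completing at a point $x\in Z^{\circ}(k)$. There $f_*\cV'$ is a direct sum of copies of $\rN\cE$ indexed by the $\Gamma$-set $f^{-1}(x)$, and the trace is the sum map. Free orbits do not contribute to Tate cohomology. What remains is the sum over $f^{-1}(x)^{\Gamma}=g^{-1}(x)$, which is the trace along $g$.
\end{proof}

\subsection{Degeneration}
Let $X_n\subset X$ be the closed subscheme defined by $I^n$.

\begin{Def}
A \emph{retraction of order $n$} of $(X,\cE)$ onto $Z$ is a $W$-morphism $r:X_n\to Z$ together with an isomorphism $r^*(\cE|_Z)\simeq\cE|_{X_n}$, both restricting to the identity on $Z$, such that $r^{-1}(D_j\cap Z)=D_j\cap X_n$ for every component $D_j$ of $D$. A \emph{retraction of infinite order} is a compatible system of retractions of all orders.
\end{Def}

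\begin{Thm}\label{Thm:Degeneration}
The spectral sequence \eqref{Eq:SS} degenerates at the second page in each of the following cases.
\begin{enumerate}
\item There is a retraction of infinite order.
\item There is a retraction of order $p$, and $m<p$.
\item We have $m\le2$.
\end{enumerate}
\end{Thm}
\begin{proof}
Only even rows are nonzero, so a nonzero differential has length at least $3$. This proves part (3), and it allows us to assume in part (2) that $p$ is odd. A retraction for $\cE$ induces one for $\cE(-D)$, so by Proposition \ref{Prop:Norm} we may assume that $\epsilon=0$. Put $\cV=\rN\cE$ and $\cW=\cE|_Z$, and let $Y=\prod_{\gamma\in\Gamma}Z$. A retraction of order $n$ gives an equivariant morphism
\[
\phi=(r\circ\gamma)_{\gamma}:X_n\to Y
\]
extending the diagonal $\Delta:Z\to Y$, and an equivariant isomorphism $\phi^*\cW^{\boxtimes p}\simeq\cV|_{X_n}$.
\smallskip

\textbf{Part (1):} Let $\widehat{\cV}$ be the sheaf $\varprojlim_n\cV/I^n\cV$, restricted to the space $Z_k$. Completion and pullback along $\phi$ give maps of complexes
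\[
\cT_Z(\cV)\longrightarrow\rT(\widehat{\cV})\longleftarrow\cT_{\Delta}(\cW^{\boxtimes p}).
\]
On a $\Gamma$-stable affine open $U$, the Tate cohomology of the $I$-adic completion of $\cV(U)$ is the $I(U)^{\Gamma}$-adic completion of $\tH^*(\cV(U))$. By Proposition \ref{Prop:Norm}, this is the part of $\tH^*(\cV(U))$ supported on $Z$. So the left arrow is a quasi-isomorphism.

Proposition \ref{Prop:Norm} also applies to $Y$ with empty boundary, since $\cW^{\boxtimes p}$ is the norm of the pullback of $\cW$ from one factor. Thus the two complexes on the right have no odd cohomology. In degree zero, restriction to $Z$ identifies the cohomology sheaf of each with the image of the injection $\cW_k\to\tH^0(\cW^{\otimes p})=\Fr^*\cW_k$. So the right arrow is a quasi-isomorphism as well.

It therefore suffices to prove degeneration for $Y$. By the K\"unneth formula, $\RG(Y,\cW^{\boxtimes p})=\RG(Z,\cW)^{\otimes p}$ equivariantly. Parts (1) and (3) of Lemma \ref{Lem:Tate} give
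\[
\dim\tH^0(Y,\cW^{\boxtimes p})+\dim\tH^1(Y,\cW^{\boxtimes p})=\dim\rH^*(Z_k,\cW).
\]
The right side is the total dimension of the terms $E_2^{a,b}$ with $a+b\in\{0,1\}$. By periodicity, all differentials vanish.
\smallskip

\textbf{Part (2):} Put $M=\cV/I^p\cV$. We will show that the hypercohomology spectral sequence of $\rT(M)$ degenerates, and that $\cT_Z(\cV)\to\rT(M)$ is split injective on cohomology sheaves. The induced morphism of spectral sequences is then injective on the second page, and so \eqref{Eq:SS} degenerates.

\textbf{Step 1: Extra symmetry.} Let $x\in Z(k)$, and choose coordinates $z_1,\dots,z_m$ on $Z$ at $x$ such that $z_1,\dots,z_c$ define the boundary. The coinvariants of $\Omega_X(x)$ map isomorphically to $\Omega_Z(x)$, so the $r^*z_j$ lift to adapted elements $x_j$. By Proposition \ref{Prop:Fixed}, the ring $\cO_{X_p}$ is locally the polynomial algebra over $r^*\cO_Z$ on the $y_{j,i}$, modulo terms of degree at least $p$. The $y_{j,i}$ are the pullbacks along $\phi$ of the standard coordinates on the logarithmic infinitesimal neighborhoods of the diagonal in $Y$, see \cite[(5.8)]{Kato}. So $\phi$ identifies $X_p$ with such a neighborhood.

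It follows that the action of $\Gamma$ on $(X_p,M)$ extends to the symmetric group $S_p$. Moreover $I/I^2=\Omega_Z\otimes J$ equivariantly, where $J$ is defined by the exact sequence
\begin{equation}\label{Eq:J}
0\to J\to W^{\oplus p}\xrightarrow{\ \mathrm{sum}\ }W\to0.
\end{equation}
Let $\Gamma^+=\Gamma\rtimes\mathbb{F}_p^{\times}$ be the normalizer of $\Gamma$ in $S_p$. Let $\rT^+(M)$ be the complex computing the Tate cohomology of $\Gamma^+$, formed with a fixed complete resolution. The group $\mathbb{F}_p^{\times}$ has order prime to $p$, and it acts faithfully on the generator $\tau$ of $\tH^2(\Gamma,W)$. So $\tH^*(\Gamma^+,W)=k[\tau^{\pm(p-1)}]$, and multiplication by powers of $\tau$ gives
\[
\rT(M)\simeq\bigoplus_{j=0}^{p-2}\rT^+(M)[-2j].
\]

\textbf{Step 2: The graded pieces.} Filter $M$ by powers of $I$. For $0\le n<p$ we have $\gr^nM=\cW^{\otimes p}\otimes\operatorname{Sym}^n(\Omega_Z\otimes J)$. Let $\eta\in\rH^1(\Gamma^+,J)$ be the class of \eqref{Eq:J}. The middle term of \eqref{Eq:J} is projective over $W[\Gamma^+]$, so cup product with $\eta$ is an isomorphism on Tate cohomology with any coefficients. Hence
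\[
\tH^*\bigl(\Gamma^+,\cW^{\otimes p}\otimes(\Omega_Z\otimes J)^{\otimes n}\bigr)
=\bigl(\Fr^*\cW_k\otimes\Omega_{Z_k}^{\otimes n}\bigr)[\tau^{\pm(p-1)}]\cdot\eta^n.
\]
The group $S_n$ permuting the $n$ factors has order prime to $p$, and it acts on $\eta^n$ by the sign. Taking coinvariants, we find that $\rT^+(\gr^nM)$ has cohomology $\Fr^*\cW_k\otimes\Omega^n_{Z_k}$ in the degrees $n+2(p-1)\Z$, and no other cohomology. This identification takes cup products to wedge products.

\textbf{Step 3: The de Rham complex.} We have $m+1<2(p-1)$, so none of the complexes $\rT^+(\gr^nM)$ has cohomology in degree $-1$ or $m+1$. The canonical truncation of $\rT^+(M)$ to the degrees $[0,m]$ is therefore filtered, with $n$-th graded piece concentrated in degree $n$. By \cite[Proposition 3.1.8]{BBD}, such an object is quasi-isomorphic to the complex formed by its graded pieces and the connecting maps. In our case this is a complex $(\Fr^*\cW_k\otimes\Omega_{Z_k}^{\bullet},\partial)$. All of $\Omega^0,\dots,\Omega^m$ occur in it, because $m<p$.

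The connecting maps satisfy the Leibniz rule for cup products. If $\cE=\cO_X$ and $f$ is a function on $Z$, then $\partial f$ is the class of the cocycle $\gamma\mapsto\gamma(r^*f)-r^*f$ with values in $I/I^2$, which is $df\cdot\eta$. Since $\partial^2=0$, it follows that $\partial=d$ on $Z_k^{\circ}$, and hence everywhere. For general $\cE$ and a local section $w$ of $\cW$, the section $w^{\otimes p}$ lifts to the invariant section $\phi^*w^{\boxtimes p}$ of $M$. So $\partial(\Fr^*w)=0$. We conclude that our complex is $\cW_k\otimes\Fr_*\Omega^{\bullet}_{Z_k}$.

By the Cartier isomorphism, its cohomology in degree zero is $\cW_k$. The map $\cT_Z(\cV)\to\rT(M)$ sends the norm of a lift of $w$ to the class of $\phi^*w^{\boxtimes p}$. It is thus split injective on cohomology sheaves in degree zero, and so in all degrees.

\textbf{Step 4: End of the proof.} The pair $Z_k$ lifts to $W$ and has dimension less than $p$. By \cite[4.2.3]{DI}, the complex $\Fr_*\Omega^{\bullet}_{Z_k}$ is isomorphic in the derived category of $\cO_{Z_k}$-modules to the sum of its shifted cohomology sheaves.

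The nonzero rows of the spectral sequence of $\rT^+(M)$ lie in the blocks $[0,m]+2(p-1)\Z$. By Step 3 and periodicity, there are no differentials within a block. A differential between two blocks has length at least $2(p-1)-m+1>m$, so it vanishes because $Z_k$ has dimension $m$. Thus the spectral sequence of $\rT^+(M)$ degenerates, and by Step 1 so does that of $\rT(M)$.
\end{proof}

\subsection{Retractions from foliations}\label{Sec:Foliations}
Let $\cF\subset\Theta_X$ be a subbundle that is closed under the Lie bracket and satisfies $\Theta_X|_Z=\Theta_Z\oplus\cF|_Z$. Suppose that $\cE$ has an integrable connection $\nabla$ along $\cF$. We call a section \emph{horizontal} if it is killed by $\nabla$.

Locally, choose lifts $y_i\in I$ of a basis of $I/I^2$. The pairing of $\cF|_Z$ with $I/I^2$ is perfect, so near $Z$ there is a basis $\partial_i$ of $\cF$ with $\partial_iy_j=\delta_{ij}$. These vector fields commute, since their brackets lie in $\cF$ and kill every $y_j$.

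\begin{Lem}\label{Lem:Unique}
If $v$ is a section of $I\cE$ whose derivatives along $\cF$ lie in $I^{n-1}\cE$, then $v$ lies in $I^n\cE$. The same holds after inverting $p$, and after completing at a point of $Z(k)$.
\end{Lem}
\begin{proof}
If $v\in I^d\cE$ with $1\le d<n$, then its image in $I^d\cE/I^{d+1}\cE$ is a homogeneous polynomial of degree $d$ in the $y_i$ whose partial derivatives vanish. By Euler's formula it is killed by $d$. It is therefore zero, because $Z$ is flat over $W$.
\end{proof}

\begin{Prop}\label{Prop:Foliation}
There is a retraction of order $p$ of $(X,\cE)$ onto $Z$. Suppose moreover that for every $x\in Z^{\circ}(k)$, with $R=\widehat{\cO}_{X,x}$, all elements of $R/IR$ and of $\cE\otimes R/IR$ have horizontal lifts to $R$ and $\cE\otimes R$, respectively. Then there is a retraction of infinite order.
\end{Prop}
\begin{proof}
Let $w$ be a local section of $\cE|_Z$ with a lift $\widetilde{w}$. In multi-index notation, put
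\[
s_n(w)=\sum_{|\alpha|<n}\frac{(-y)^{\alpha}}{\alpha!}\,\nabla_{\partial}^{\alpha}\widetilde{w}\ \in\ (\cE/I^n\cE)[1/p].
\]
This is a lift of $w$ whose derivatives vanish modulo $I^{n-1}$, and by Lemma \ref{Lem:Unique} it is the only such lift. So the maps $s_n$ glue, and they are compatible with changing $n$, with products and with horizontal maps.

Suppose that $s_n$ is integral for $\cO_X$, for $\cE$ and for the ideals $\cO_X(-D_j)$, which are stable under $\cF$. Then the first map is a ring homomorphism and defines $r$, the second gives $r^*(\cE|_Z)\simeq\cE|_{X_n}$, and the third shows that $r$ respects the boundary. For $n=p$, integrality is clear from the formula.

Now let $n$ be arbitrary, and make the additional assumption. By Lemma \ref{Lem:Unique}, the section $s_n(w)$ is integral after completing at any point of $Z^{\circ}(k)$. So its image in $(\cE/I^n\cE)\otimes\Q_p/\Z_p$ is supported on the boundary. This sheaf is a union of iterated extensions of vector bundles on $Z_k$, so the image is zero. The same argument applies to $\cO_X$ and $\cO_X(-D_j)$.
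\end{proof}

\section{Fixed points of compactified Shimura varieties}\label{Sec:Shimura}
The aim of this section is to verify the hypotheses of Section \ref{Sec:Smith} for the Piatetski-Shapiro construction and its Hecke correspondences.

\subsection{The Piatetski-Shapiro construction}\label{Sec:PS}
Let $\f/\f_0$ be a Galois extension of totally real fields, with group $\Gamma$ of arbitrary order. Let $S$ be a finite set of primes with $p\notin S$, outside of which $\f/\Q$ is unramified. Let $\Lambda$ be a finite projective $\cO_{\f_0}[1/S]$-module with a perfect alternating form, and let $\cG^{\flat}\subset\operatorname{Sp}(\Lambda)$ be a closed reductive subgroup scheme. Using trace forms, we regard $\Lambda$ and $\Lambda_{\f}=\Lambda\otimes_{\cO_{\f_0}}\cO_{\f}$ as self-dual symplectic $\Z[1/S]$-modules. Let
\[
\cG=\mathbb{G}_m\cdot\Res_{\cO_{\f_0}/\Z}\cG^{\flat}\subset\operatorname{GSp}(\Lambda),\qquad
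\cH=\mathbb{G}_m\cdot\Res_{\cO_{\f}/\Z}\cG^{\flat}_{\cO_{\f}}\subset\operatorname{GSp}(\Lambda_{\f}).
\]
These are reductive over $\Z[1/S]$, being quotients of reductive group schemes by central subgroups of multiplicative type. Let $\g\subset\h$ be their generic fibers. We assume given a Shimura datum $\gx$ for which $\g\subset\operatorname{GSp}(\Lambda_{\Q})$ is a Hodge embedding. It induces a datum $\hy$ of Hodge type, on which $\Gamma$ acts through its action on $\Lambda_{\f}$.

Every datum of Hodge type with a hyperspecial subgroup at $p$ arises in this way for $\f_0=\Q$ and large enough $S$. Indeed, a suitable lattice exists by \cite[Lemma 2.3.1]{Kisin}, \cite{KMP} and Zarhin's trick, and we let $\cG^{\flat}$ be the closure of the identity component of $\g\cap\operatorname{Sp}(\Lambda_{\Q})$.

\subsubsection{}\label{Sec:Idempotent}
Choose an idempotent $e\in\cO_{\f}\otimes W$ whose $\Gamma$-translates are orthogonal and sum to $1$. If the primes of $\f_0$ above $p$ split completely in $\f$, then we choose $e$ in $\cO_{\f}\otimes\Z_p$. We have $e\Lambda_{\f,W}=\Lambda_W$, and the action on this summand defines a homomorphism $\pr:\cH_W\to\cG_W$. The maps $\pr\circ\gamma$ embed $\cH_W$ in $\prod_{\Gamma}\cG_W$ as a subgroup containing the derived group, with $\Gamma$ permuting the factors. There is a similar embedding over $\mathbb{R}$. It follows that $\h^{\Gamma}=\g$ and $\mathsf{Y}^{\Gamma}=\mathsf{X}$.

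Fix an embedding $W\to\mathbb{C}$. Choose a Hodge cocharacter of $\cG_W$, with centralizer $L$, and let $P\supset L$ be the stabilizer of the Hodge filtration. Choose a Borel pair in $L$. A \emph{weight} $\kappa$ is a dominant character of its torus, and $V_{\kappa}$ is the corresponding dual Weyl module of $L$, inflated to $P$. Taking products over $\Gamma$ and intersecting with $\cH_W$ gives the same data for $\cH$. Let $\kappa_{\f}$ be the restriction of $(\kappa,\dots,\kappa)$. Then
\begin{equation}\label{Eq:Weights}
V_{\kappa_{\f}}=\bigotimes_{\gamma\in\Gamma}(\pr\circ\gamma)^*V_{\kappa}.
\end{equation}

\subsection{Hecke algebras}
Let $\A'$ be the finite adeles away from $S$ and $p$. Let $K'_{\g}\subset\g(\A')$ be the product of the groups $\cG(\Z_{\ell})$, and let $\bT_{\g}$ be the corresponding Hecke algebra with coefficients in $\Z$. For each $\ell\notin S\cup\{p\}$, choose a Borel pair in $\cG^{\flat}$ over $\cO_{\f_0}\otimes\Z_{\ell}$. This gives Borel pairs in $\cG$, and we let $T_{\g},U_{\g}\subset\g(\A')$ be the restricted products of the tori and of the unipotent radicals. Put $\Pi_{\g}=T_{\g}/(T_{\g}\cap K'_{\g})$, which is the sum over $\ell$ of the lattices of $\Q_{\ell}$-rational cocharacters. We use the same notation for $\h$. Then $U_{\h}^{\Gamma}=U_{\g}$ and $\Pi_{\h}^{\Gamma}=\Pi_{\g}$, and there is a norm map $\Nm=\sum_{\gamma}\gamma:\Pi_{\h}\to\Pi_{\g}$.

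The unnormalized Satake transform is the ring homomorphism
\[
\Sat_{\g}:\bT_{\g}\to\Z[\Pi_{\g}],\qquad \Sat_{\g}(t)(\lambda)=\sum_{g\in U_{\g}\lambda K'_{\g}/K'_{\g}}t(g).
\]
By the Satake isomorphism with coefficients in $k$, see \cite[Section 7]{TV}, every eigensystem $\chi$ has the form $\theta\circ\Sat_{\g}$ for a character $\theta:\Pi_{\g}\to k^{\times}$, which is unique up to the twisted action of the Weyl groups. Its \emph{base change} is
\[
\chi_{\f}=\theta\circ\Nm\circ\Sat_{\h}.
\]
The modulus character for $\h$ is the composite of $\Nm$ and the one for $\g$. So $\chi_{\f}$ does not depend on $\theta$, and it is given by the usual base change of Satake parameters. It is $\Gamma$-invariant, and base change is transitive in towers.

Following \cite{TV}, for $t\in\bT_{\h}^{\Gamma}$ we let $\Br(t)\in\bT_{\g}$ be the restriction of $t$ to $\g(\A')$.

\begin{Lem}\label{Lem:Brauer}
Suppose that $\Gamma$ has order $p$.
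\begin{enumerate}
\item We have $(\h(\A')/K'_{\h})^{\Gamma}=\g(\A')/K'_{\g}$.
\item We have $\chi_{\f}(t)=\chi(\Br(t))^p$ for all $t\in\bT_{\h}^{\Gamma}$.
\end{enumerate}
\end{Lem}
\begin{proof}
By the Iwasawa decomposition, $\h(\A')/K'_{\h}$ is the disjoint union of the sets $U_{\h}\lambda K'_{\h}/K'_{\h}$ for $\lambda\in\Pi_{\h}$. Such a set can contain a fixed point only if $\lambda\in\Pi_{\g}$. In that case it is equivariantly isomorphic to $U_{\h}/U_{\lambda}$, where $U_{\lambda}=U_{\h}\cap\lambda K'_{\h}\lambda^{-1}$ is a product of pro-$\ell$ groups with $\ell\neq p$. A $\Gamma$-stable coset of $U_{\lambda}$ is an inverse limit of finite $\Gamma$-sets of order prime to $p$, so it has a fixed point. Therefore
\[
(U_{\h}\lambda K'_{\h}/K'_{\h})^{\Gamma}=U_{\g}\lambda K'_{\g}/K'_{\g},
\]
which proves (1).

Put $c_{\lambda}=\Sat_{\h}(t)(\lambda)$, a $\Gamma$-invariant function of $\lambda$. The displayed equality shows that $c_{\lambda}\equiv\Sat_{\g}(\Br(t))(\lambda)$ modulo $p$ for $\lambda\in\Pi_{\g}$. Free orbits in $\Pi_{\h}$ contribute zero in $k$ to $\chi_{\f}(t)=\sum c_{\lambda}\theta(\Nm\lambda)$. Hence
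\[
\chi_{\f}(t)=\sum_{\lambda\in\Pi_{\g}}c_{\lambda}\theta(\lambda)^p=\chi(\Br(t))^p.\qedhere
\]
\end{proof}

\subsection{Toroidal compactifications}
Let $K=\cH(\Z_p)K^p$ with $K^p=K_SK'_{\h}$ neat and $\Gamma$-stable. Let $\scrs_K\hy$ and $\scrs_{K^{\Gamma}}\gx$ be the smooth integral canonical models of \cite{Kisin,KMP}, base changed to $W$. We will use the following results of Madapusi Pera, which hold for both data and all neat levels away from $p$, see \cite[Theorems 1 and 2, Sections 4.1 and 4.3]{MP}.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} A projective admissible cone decomposition determines a normal projective compactification, which does not depend on the Hodge embedding. If the decomposition is smooth and has no self-intersections, then the compactification with its boundary is a pair.
\item\label{T2} The prime-to-$p$ Hecke maps and the elements of $\Gamma$ extend to the compactifications whenever they respect the cone decompositions. The map $\scrs_{K^{\Gamma}}\gx\to\scrs_K\hy$ extends to a finite morphism if the decomposition for $\g$ is induced from the one for $\h$.
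\item\label{T3} The $\cH$-torsor $\cP$ of tensor-preserving trivializations of the de Rham homology of the universal abelian scheme extends canonically to the pairs of \ref{T1}. So do its integrable connection, which acquires logarithmic poles, and its reduction $\cQ$ to the Hodge parabolic $P_{\h}$. The Kodaira--Spencer map $\Theta\to\cQ\times^{P_{\h}}(\operatorname{Lie}\cH/\operatorname{Lie}P_{\h})$ is an isomorphism. These structures are compatible with the maps of \ref{T2}.
\end{enumerate}

The last two assertions of \ref{T3} can be checked on the union of the interior and the generic fiber, whose complement has codimension two. The extended Hecke maps between pairs are toroidal. They are therefore covers, by the vanishing theorems for the structure sheaf and the dualizing sheaf under subdivisions of fans, see \cite[Chapter I, Section 3]{KKMS}.

The automorphic vector bundle of a given weight is obtained by twisting the dual Weyl module by $\cQ$. Its cohomology does not depend on the cone decomposition. The Hecke algebra acts on it by pullback and trace along compactified correspondences, as in \cite{Boxer,GK}.

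\subsubsection{}\label{Sec:Strict}
For the rest of Section \ref{Sec:Shimura} we assume that $\Gamma$ has order $p$. Any finitely many projective cone decompositions have a common $\Gamma$-invariant projective refinement that is smooth, has no self-intersections, and in which every $\Gamma$-stable cone is fixed pointwise. One takes a common refinement of all translates, subdivides barycentrically, and then refines equivariantly to a smooth decomposition, as in \cite{AW}. We call the resulting compactifications \emph{strict}. Fix a strict compactification $(X,D)$ of $\scrs_K\hy$.

Let $\cQ_0\subset\cP_0$ be the $P$-torsor and the $\cG$-torsor obtained by pushing out $\cQ\subset\cP$ along $\pr$. Put
\[
\cE=\cQ_0\times^PV_{\kappa},\qquad \Theta_0=\cQ_0\times^P(\operatorname{Lie}\cG/\operatorname{Lie}P).
\]
By \eqref{Eq:Weights} and \ref{T3}, there are $\Gamma$-equivariant isomorphisms
\begin{equation}\label{Eq:NormBundle}
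\cV_{\kappa_{\f}}\simeq\rN\cE,\qquad \Theta_X\simeq\bigoplus_{\gamma\in\Gamma}\gamma^*\Theta_0.
\end{equation}

\subsection{Fixed points of Hecke correspondences}
Let $\Xi\subset\h(\A')$ be a $\Gamma$-stable finite union of double cosets of $K'_{\h}$. Writing $\scrs_{K_p}\hy$ for the limit over all levels away from $p$, the Hecke correspondence of $\Xi$ is
\[
\scrs_{K_p}\hy\times^{K^p}(\Xi/K'_{\h}),\qquad \pi_1[x,h]=[x],\quad\pi_2[x,h]=[xh].
\]
It is a disjoint union of integral models of smaller level, and $\Gamma$ acts on it. We choose a strict compactification $X_{\Xi}$ to which $\pi_1$ and $\pi_2$ extend.

\begin{Prop}\label{Prop:ShimuraFixed}
The actions of $\Gamma$ on $X$ and $X_{\Xi}$ are of diagonal type. Moreover:
\begin{enumerate}
\item The compactification $Z$ of $\scrs_{K^{\Gamma}}\gx$ for the induced cone decomposition maps isomorphically to a union of components of $X^{\fix}$.
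\item We have $X_{\Xi}^{\fix}\cap\pi_1^{-1}(Z)=X_{\Xi}^{\fix}\cap\pi_2^{-1}(Z)$. This scheme $Z_{\Xi}$ is a toroidal compactification of the Hecke correspondence of $\Xi\cap\g(\A')$, and both maps $Z_{\Xi}\to Z$ are covers.
\end{enumerate}
\end{Prop}
\begin{proof}
Strictness implies that the boundary components through a fixed point are $\Gamma$-stable. The second isomorphism in \eqref{Eq:NormBundle}, which also holds on $X_{\Xi}$, shows that the fibers of $\Omega$ at fixed points are free. So both actions are of diagonal type.

For (1) we first work over $\mathbb{C}$. As $K$ is neat and $\hy$ is of Hodge type, the group $\h(\Q)$ acts freely on $\mathsf{Y}\times\h(\A_f)/K$, see \cite[Section 3.2]{vHS}. If $h\in\h(\Q)$ takes one point of $\mathsf{X}\times\g(\A_f)/K^{\Gamma}$ to another, then so does $\sigma(h)$, and hence $h\in\g(\Q)$. Thus the map of complex Shimura varieties is injective. Near such a point, the uniformization map is an equivariant local isomorphism, and $\mathsf{Y}^{\Gamma}=\mathsf{X}$. So the Shimura variety for $\g$ is open in the fixed locus.

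By \ref{T2}, the map from $Z$ to $X^{\fix}$ is therefore finite and birational onto a union of components. The target is smooth by Proposition \ref{Prop:Fixed}, so (1) follows from Zariski's main theorem.

For (2), we have
\[
\pi_1^{-1}(Z^{\circ})=\scrs_{K_p^{\Gamma}}\gx\times^{K^{p,\Gamma}}(\Xi/K'_{\h}),
\]
with $\Gamma$ acting through the second factor. By Lemma \ref{Lem:Brauer}(1), its fixed locus is the Hecke correspondence of $\Xi\cap\g(\A')$. Replacing $\Xi$ by $\Xi^{-1}$ gives the same answer for $\pi_2$. Arguing as for (1), the closure of this correspondence is its compactification for the induced cone decomposition. The maps to $Z$ are then extended Hecke maps for $\g$, so they are covers.
\end{proof}

By \ref{T3}, the torsors $\cQ_0\subset\cP_0$ restrict on $Z$ to the de Rham torsors for $\g$. In particular $\cE|_Z=\cV_{\kappa}$.

\subsection{Retractions}
\begin{Prop}\label{Prop:Retraction}
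There is a retraction of order $p$ of $(X,\cE)$ onto $Z$. If the primes of $\f_0$ above $p$ split in $\f$, then there is one of infinite order.
\end{Prop}
\begin{proof}
Let $\cF$ be the kernel of the projection $\Theta_X\to\Theta_0$. By the definition of the Kodaira--Spencer map, it consists of the vector fields whose horizontal lift to $\cP_0$ is tangent to $\cQ_0$. Since the connection on $\cP_0$ is integrable, $\cF$ is closed under brackets, and $\cQ_0$ and $\cE$ have integrable connections along $\cF$. The map $\Theta_Z\to\Theta_0|_Z$ is the Kodaira--Spencer isomorphism for $\g$, so $\Theta_X|_Z=\Theta_Z\oplus\cF|_Z$. The first claim now follows from Proposition \ref{Prop:Foliation}.

In the split case, we verify the additional assumption of that proposition. Fix $x\in Z^{\circ}(k)$, and put $R=\widehat{\cO}_{X,x}$ and $R_0=R/IR$. Let $R^{\cF}\subset R$ be the subring of horizontal elements. It injects into $R_0$ by Lemma \ref{Lem:Unique}.

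\textbf{Step 1: Functions.} Let $\mathcal{A}$ be the universal abelian scheme over $X^{\circ}$, up to prime-to-$p$ isogeny. The action of $\cO_{\f}$ on its generic fiber extends to $X^{\circ}$ by normality. Since $e\in\cO_{\f}\otimes\Z_p$, we can form the $p$-divisible group $\mathbb{X}=e\mathcal{A}[p^{\infty}]$ over $R$. As a filtered module with connection, its Dieudonn\'e module is
\[
\mathbb{D}=e\,\rH_1^{\mathrm{dR}}(\mathcal{A}/R)=\cP_0\times^{\cG}\Lambda_W.
\]
Let $u:R^{\mathrm{univ}}\to R$ be the map classifying $\mathbb{X}$, where $R^{\mathrm{univ}}$ is the universal deformation ring of $\mathbb{X}_x$. By Grothendieck--Messing theory, the derivative of $u$ is the Kodaira--Spencer map of $\mathbb{D}$. This is the composite
\[
\Theta_X\to\Theta_0\to\operatorname{Hom}(\operatorname{Fil}\mathbb{D},\mathbb{D}/\operatorname{Fil}\mathbb{D}).
\]
The second arrow is a split injection, since it comes from a weight space of the Hodge cocharacter in the inclusion $\operatorname{Lie}\cG_W\subset\operatorname{End}(\Lambda_W)$.

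It follows that $u$ takes values in $R^{\cF}$. It also follows that $R^{\mathrm{univ}}\to R_0$ is injective on tangent spaces, hence is a surjection of rings. Therefore $R^{\cF}\to R_0$ is an isomorphism.

\textbf{Step 2: Vector bundles.} By Step 1, the $p$-divisible group $\mathbb{X}$ is pulled back from $R^{\cF}$. The same then holds for $\mathbb{D}$ with its connection, so every element of $\mathbb{D}\otimes R_0$ has a horizontal lift. Choose a point of $\cQ_0(R_0)$. It is an isomorphism $\Lambda_W\otimes R_0\to\mathbb{D}\otimes R_0$, and it lifts to a horizontal isomorphism $\beta:\Lambda_W\otimes R\to\mathbb{D}$.

The torsor $\cQ_0$ is a closed subscheme of the scheme of all such isomorphisms. Let $\mathfrak{a}\subset IR$ be the pullback of its ideal along $\beta$. The horizontal lifts of $\cF$ are tangent both to $\cQ_0$ and to the section $\beta$, so $\mathfrak{a}$ is stable under $\cF$. By Lemma \ref{Lem:Unique} and induction, we have $\mathfrak{a}\subset I^nR$ for all $n$, and so $\mathfrak{a}=0$. Thus $\beta$ is a horizontal section of $\cQ_0$, and $\cE\otimes R$ has a horizontal basis. Together with Step 1, this shows that every element of $\cE\otimes R_0$ has a horizontal lift.
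\end{proof}

\section{Base change}\label{Sec:BaseChange}
We keep the notation of Section \ref{Sec:Shimura}, and fix a weight $\kappa$ and $\epsilon\in\{0,1\}$.

\subsection{Tate cohomology of Shimura varieties}
Assume that $\Gamma$ has order $p$, and put $C=\RG(X,\cV_{\kappa_{\f}}^{\epsilon})$. For $\Xi$ as above, the Hecke action on $\cQ$ gives a $\Gamma$-equivariant isomorphism $\pi_2^*\cQ\simeq\pi_1^*\cQ$. Pullback along $\pi_2$ followed by the trace along $\pi_1$ thus defines an endomorphism $t_{\Xi}$ of $C$ in the derived category of $W[\Gamma]$-modules. On cohomology it is the Hecke operator of the characteristic function $1_{\Xi}$.

\begin{Prop}\label{Prop:Filtration}
Assume Hypothesis \ref{Hyp:Main}. Then the direct summand
\[
\tH^0_Z(X,\cV^{\epsilon}_{\kappa_{\f}})\oplus\tH^1_Z(X,\cV^{\epsilon}_{\kappa_{\f}})\ \subset\ \tH^0(C)\oplus\tH^1(C)
\]
has a filtration with graded pieces $\rH^a(Z_k,\cV_{\kappa}^{\epsilon})^{(p)}$, one for each $a$. Each $t_{\Xi}$ preserves the summand and its filtration, and acts on the graded pieces by the Frobenius twist of $\Br(1_{\Xi})$.
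\end{Prop}
\begin{proof}
By \eqref{Eq:NormBundle} and Proposition \ref{Prop:ShimuraFixed}, we have the spectral sequence \eqref{Eq:SS} for $\cE$, with $\cE|_Z=\cV_{\kappa}$. The isomorphism $\pi_2^*\cV_{\kappa_{\f}}\simeq\pi_1^*\cV_{\kappa_{\f}}$ is the norm of the isomorphism $\pi_2^*\cE\simeq\pi_1^*\cE$. The latter restricts on $Z_{\Xi}$ to the isomorphism defining the Hecke operator of $\Xi\cap\g(\A')$.

By Proposition \ref{Prop:ShimuraFixed}(2), Lemma \ref{Lem:Trace} applies to both $\pi_1$ and $\pi_2$. So $t_{\Xi}$ acts on the spectral sequence, and on the second page it acts by the Frobenius twist of $\Br(1_{\Xi})$. The spectral sequence degenerates by Proposition \ref{Prop:Retraction} and Theorem \ref{Thm:Degeneration}.
\end{proof}

\subsubsection{}
Let $\psi$ be a $\Gamma$-invariant eigensystem for $\h$. Consider the finite set consisting of the eigensystems in $\rH^*(C_k)$ and the base changes of the eigensystems in $\rH^*(Z_k,\cV^{\epsilon}_{\kappa})$. Choose $t_0\in W\otimes\bT_{\h}$ with $\psi(t_0)=1$ and $\psi'(t_0)=0$ for all $\psi'\neq\psi$ in this set. Since $\psi$ is invariant, the invariant element $t=\prod_{\gamma}\gamma(t_0)$ has the same properties.

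Write $t=\sum a_{\Xi}1_{\Xi}$, where $a_{\Xi}\in W$ and $\Xi$ runs over unions of $\Gamma$-orbits of double cosets, and let $t$ act on $C$ by $\sum a_{\Xi}t_{\Xi}$. By Fitting's lemma in the bounded derived category of finite $k[\Gamma]$-modules, $C_k$ is the sum of a complex $C_{\psi}$ on which $t$ is invertible and one on which it is nilpotent. By the choice of $t$ we have $\rH^*(C_{\psi})=\rH^*(C_k)_{\psi}$. This property determines the summand $C_{\psi}$ up to isomorphism.

\begin{Thm}\label{Thm:Tate}
Assume Hypothesis \ref{Hyp:Main} and that $\Gamma$ has order $p$. Then
\[
\sum_{\chi_{\f}=\psi}\mult_{\kappa}(\chi)\le\dim\tH^0(C_{\psi}).
\]
If $Z^{\circ}(\mathbb{C})=X^{\circ}(\mathbb{C})^{\Gamma}$, then equality holds, and the left side is nonzero if and only if $C_{\psi}$ is not perfect over $k[\Gamma]$.
\end{Thm}
\begin{proof}
By Lemma \ref{Lem:Tate}(1), the right side is the dimension of the part of $\tH^0(C)\oplus\tH^1(C)$ on which $t$ is invertible. We compute this part for the summand of Proposition \ref{Prop:Filtration}. On the Frobenius twist of $\rH^a(Z_k,\cV^{\epsilon}_{\kappa})_{\chi}$, the operators $t_{\Xi}$ commute, and each has the single eigenvalue $\chi(\Br(1_{\Xi}))^p$. By Lemma \ref{Lem:Brauer}(2), the only eigenvalue of $t$ there is
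\[
\sum_{\Xi}a_{\Xi}\,\chi(\Br(1_{\Xi}))^p=\chi_{\f}(t).
\]
This is $1$ if $\chi_{\f}=\psi$ and $0$ otherwise, which proves the inequality.

If $Z^{\circ}(\mathbb{C})=X^{\circ}(\mathbb{C})^{\Gamma}$, then $Z=X^{\fix}$, because $X^{\fix}$ is smooth over $W$. So the summand is all of $\tH^0(C)\oplus\tH^1(C)$, and equality holds. The last claim follows from the criterion for perfectness in Section \ref{Sec:TatePrelim}.
\end{proof}

\subsection{Base change for \texorpdfstring{$p$}{p}-extensions}
We now drop the assumption that $\Gamma$ has order $p$.

\begin{Thm}\label{Thm:BaseChange}
Assume Hypothesis \ref{Hyp:Main}. Then every eigensystem $\psi$ for $\h$ satisfies
\[
\sum_{\chi_{\f}=\psi}\mult_{\kappa}(\chi)\le\mult_{\kappa_{\f}}(\psi).
\]
\end{Thm}
\begin{proof}
Suppose first that $\Gamma$ has order $p$. We may assume that $\psi$ is $\Gamma$-invariant, since otherwise the sum is empty. Lemma \ref{Lem:Tate}(2), applied to the part where $t$ is invertible, gives
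\[
\dim\tH^0(C_{\psi})\le\dim\rH^*(C_{\psi})=\mult_{\kappa_{\f}}(\psi),
\]
and we conclude by Theorem \ref{Thm:Tate}.

It remains to treat case (a) of Hypothesis \ref{Hyp:Main} in general. Choose normal subgroups $\Gamma=\Gamma_0\supset\Gamma_1\supset\dots\supset\Gamma_n=1$ with successive quotients of order $p$. Put $\f_i=\f^{\Gamma_i}$ and $K_i=K^{\Gamma_i}$. Each extension $\f_{i+1}/\f_i$ is cyclic of degree $p$ and split above $p$. Together with $\Lambda_{\f_i}$ and the level $K_{i+1}$, it is an instance of the setting of Section \ref{Sec:Shimura}, and the fixed subgroup of $K_{i+1}$ is $K_i$. So the inequality holds at each step. Base change of eigensystems and of weights is transitive, and the theorem follows by induction on $n$.
\end{proof}

\begin{Rem}\label{Rem:Inert}
Suppose that $\Gamma$ has order $p$. Hypothesis \ref{Hyp:Main} was used only for the degeneration of \eqref{Eq:SS}: the spectral sequence and its Hecke action exist whenever $p$ is unramified in $\f$. Its nonzero differentials have length at least $3$. So the conclusion of Theorem \ref{Thm:BaseChange} also holds for any $\psi$ such that the eigensystems $\chi$ with $\chi_{\f}=\psi$ together occupy at most three consecutive cohomological degrees. We do not know whether \eqref{Eq:SS} always degenerates at inert primes.
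\end{Rem}

\begin{thebibliography}{99}
\bibitem{AW} D.~Abramovich and J.~Wang, \emph{Equivariant resolution of singularities in characteristic $0$}, Math. Res. Lett. \textbf{4} (1997).
\bibitem{Ash} A.~Ash, \emph{Smith theory and Hecke operators}, J. Algebra \textbf{259} (2003).
\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).
\bibitem{Boxer} G.~Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, Ph.D. thesis, Harvard University, 2015.
\bibitem{Clozel} L.~Clozel, \emph{Formes modulaires sur la $\Z_p$-extension cyclotomique de $\Q$}, Pacific J. Math. \textbf{268} (2014).
\bibitem{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).
\bibitem{DS} F.~Diamond and S.~Sasaki, \emph{A Serre weight conjecture for geometric Hilbert modular forms in characteristic $p$}, J. Eur. Math. Soc. \textbf{25} (2023).
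\bibitem{Feng} T.~Feng, \emph{Smith theory and cyclic base change functoriality}, Forum Math. Pi \textbf{12} (2024).
\bibitem{GeeKassaei} T.~Gee and P.~Kassaei, \emph{Companion forms in parallel weight one}, Compos. Math. \textbf{149} (2013).
\bibitem{GK} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).
\bibitem{GdS} E.~Goren and E.~de Shalit, \emph{Foliations on Shimura varieties in positive characteristic}, arXiv preprint, 2022.
\bibitem{vHS} P.~van Hoften and J.~Sempliner, \emph{On the Piatetski-Shapiro construction for integral models of Shimura varieties}, arXiv preprint, 2024.
\bibitem{Kaledin} D.~Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie}, Pure Appl. Math. Q. \textbf{4} (2008).
\bibitem{Kato} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
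\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.
\bibitem{KMP} W.~Kim and K.~Madapusi Pera, \emph{$2$-adic integral canonical models}, Forum Math. Sigma \textbf{4} (2016).
\bibitem{Kisin} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{23} (2010).
\bibitem{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).
\bibitem{RW} J.~Ritter and A.~Weiss, \emph{Congruences between abelian pseudomeasures}, Math. Res. Lett. \textbf{15} (2008).
\bibitem{TV} D.~Treumann and A.~Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. \textbf{183} (2016).
\end{thebibliography}
\end{document}
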